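# Tangent spaces to Schubert varieties in all types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a combinatorial rule for the whole Zariski tangent space of any Schubert variety at any torus-fixed point, for every semisimple group in characteristic 0. Graham and Kreiman showed that an integrally indecomposable inversion root is a tangent weight exactly when deleting the corresponding letter from a reduced word for the point leaves a reduced word for the Schubert variety. We remove the indecomposability hypothesis. In simply laced types, the test must hold for every decomposition of the root into inversion roots. In the other types, the same rule applies after unfolding the Dynkin diagram.

## 1. Introduction

Let $G$ be a semisimple group over an algebraically closed field of characteristic 0. Let $B,B^-$ be opposite Borel subgroups, $T=B\cap B^-$, $W$ the Weyl group, and $\alpha_i$ ($i\in I$) the simple roots. For $x,w\in W$ put
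$$X^w=\overline{B^-wB/B},\qquad C_x=BxB/B,\qquad Y_x^w=X^w\cap C_x .$$
Fix a reduced word $\mathbf s=(s_{i_1},\dots,s_{i_l})$ for $x$, and let $\gamma_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$.

For $w\le x$, the weights of $T_xX^w$ are the roots $\beta<0$ with $x^{-1}\beta<0$, together with the weights of $T_xY_x^w$. The latter form a subset of $\{\gamma_1,\dots,\gamma_l\}$, and the problem is to identify this subset. The problem for $G/P$ reduces to the same question [GK1, Lemma 5.1 and §6.1].

Let $\delta(\mathbf q)$ be the Demazure product of a word $\mathbf q$. Thus $\delta(\mathbf q)\ge w$ if and only if $\mathbf q$ contains a reduced word for $w$ [KM, Lemma 3.4]. For $\mathbf a\in\mathbb N^l$, where $0\in\mathbb N$, put $|\mathbf a|=\sum a_k\gamma_k$. Let $\mathbf s\setminus\mathbf a$ be the word obtained from $\mathbf s$ by deleting the $k$-th letter whenever $a_k>0$.

### Previous results

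* Lakshmibai and Seshadri [LS] determined the tangent spaces in type $A$. Lakshmibai [Lak] gave case-by-case formulas in types $B,C,D$, and also a description at the base point by weight multiplicities. See [BL, Chapter 5].
* Polo [Po] showed in all types that tangency is equivalent to the membership of a certain vector in a Demazure module. This leaves a linear algebra problem in a representation of $G$.
* The root $\gamma_j$ is the weight of a $T$-stable curve in $Y_x^w$ if and only if $s_{\gamma_j}x\ge w$ (Carrell–Peterson [Car]). Such curves span the tangent space at smooth points, but not in general. Kumar [Kum] characterized the smooth points. Hong, Lee and Lee [HLL] recently classified the base-point tangent spaces of smooth Schubert varieties.
* Graham and Kreiman [GK1, Theorem A] proved that, *if $\gamma_j$ is not a sum of other $\gamma_k$*, then $\gamma_j$ is a tangent weight if and only if $\delta(s_{i_1},\dots,\widehat{s_{i_j}},\dots,s_{i_l})\ge w$. This fails without the hypothesis, already in type $A_2$. In [GK2] they proved that every tangent weight lies in the cone spanned by the curve weights. They also showed that the two sets coincide for certain special $x$ in simply laced types.

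To my knowledge, no combinatorial description of the whole tangent space at an arbitrary fixed point was known in types $E_6,E_7,E_8,F_4$, and no single rule covered the classical types.

### New results

A function $f$ on a $T$-variety has *degree* $\nu$ if $f(tc)=\nu(t)f(c)$ for all $t\in T$. Put $\Gamma_x=\sum_k\mathbb N\gamma_k$.

**Theorem 1.** *Let $G$ be simply laced, let $w\le x$, and let $1\le j\le l$. The following are equivalent.*

(a) *$\gamma_j$ is a weight of $T_xY_x^w$, or equivalently of $T_xX^w$.*

(b) *$\delta(\mathbf s\setminus\mathbf a)\ge w$ for every $\mathbf a\in\mathbb N^l$ with $|\mathbf a|=\gamma_j$.*

(c) *No nonzero regular function of degree $\gamma_j$ on $C_x$ vanishes on $Y_x^w$.*

(d) *In the equivariant $K$-class $i_x^*[\mathcal O_{X^w}]=\sum_\nu c_\nu e^{-\nu}$, we have $c_\nu=0$ for all $\nu\neq0$ with $\gamma_j-\nu\in\Gamma_x$.*

If $\gamma_j$ is integrally indecomposable, only one $\mathbf a$ occurs in (b), and (b) is the test of Graham and Kreiman. By (d), the localized $K$-class determines the entire tangent space. This is false for general $T$-varieties; compare [GK1, Example 3.4].

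For the remaining types we may take $G$ simply connected and write $G=\tilde G^\sigma$. Here $\tilde G$ is simply connected and simply laced, and $\sigma$ is a pinned automorphism such that no $\sigma$-orbit contains adjacent vertices. Factors of types $B_n,C_n,F_4,G_2$ come from $D_{n+1},A_{2n-1},E_6,D_4$ respectively, and $\sigma$ is trivial on the other factors. Each $i\in I$ is a $\sigma$-orbit of vertices, and $W\subseteq\tilde W$ via $s_i=\prod_{p\in i}s_p$.

Expanding each letter of $\mathbf s$ in this way gives a reduced word $\tilde{\mathbf s}$ for $x$ in $\tilde W$. Its positions are the pairs $(k,p)$ with $p\in i_k$. The corresponding roots are $\tilde\gamma_{k,p}=s_{i_1}\cdots s_{i_{k-1}}\tilde\alpha_p$.

**Theorem 2.** *Let $G$ be of any type, let $w\le x$, and choose any $p\in i_j$. Then $\gamma_j$ is a weight of $T_xX^w$ if and only if*
$$\delta(\tilde{\mathbf s}\setminus\mathbf a)\ge w\ \text{ in }\tilde W\quad\text{whenever}\quad \sum_{k,q}a_{k,q}\,\tilde\gamma_{k,q}=\tilde\gamma_{j,p},\quad a_{k,q}\in\mathbb N .$$

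The unfolding cannot be omitted (Example 8).

The main point is the implication (a)⇒(c). We use the basis of functions on the unipotent radical of $B$ that is defined by characteristic cycles on spaces of quiver representations. We show that the ideal of $Y_x^w$ is spanned by part of this basis. We also show that *every* basis element whose degree is a root has a nonzero linear term.

Schubert varieties are defined over $\mathbb Q$, and their tangent weights are unchanged by field extensions in characteristic 0. We therefore work over $\mathbb C$, with $G$ simply connected. Let $e_i,f_i$ be Chevalley generators, and put
$$\bar s_i=\exp(-e_i)\exp(f_i)\exp(-e_i),\qquad P_i=B^-\cup B^-s_iB^-.$$

## 2. Leading coefficients

In this section $G$ has any type. Let $A_x=\mathbb C[C_x]$, a polynomial ring with generators of degrees $\gamma_1,\dots,\gamma_l$. Let $J_x^w\subseteq A_x$ be the ideal of $Y_x^w$. It is the unit ideal if $w\not\le x$. We use two known facts.

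First, near $xB$ the pair $(G/B,X^w)$ is the product of $(C_x,Y_x^w)$ with an affine space [KL, Lemma A.4]. Hence the scheme $X^w\cap C_x$ is reduced, and it has dimension $\ell(x)-\ell(w)$ when nonempty.

Second, $Y_x^w$ has the same Hilbert function as the Stanley–Reisner scheme of the subword complex [Kn]. Explicitly,
$$\dim (A_x/J_x^w)_\nu=\#\{\mathbf a\in\mathbb N^l:\ |\mathbf a|=\nu,\ \delta(\mathbf s\setminus\mathbf a)\ge w\}.\tag{1}$$

Suppose $x'=s_ix>x$. The map $(t,c)\mapsto\exp(te_i)\bar s_ic$ is an isomorphism $\mathbb A^1\times C_x\to C_{x'}$, so $A_{x'}=A_x[t]$. For an ideal $J\subseteq A_x[t]$, let $L_nJ\subseteq A_x$ be the ideal formed by the coefficients of $t^n$ in the elements of $J$ of $t$-degree at most $n$. Note that $L_nJ\subseteq L_{n+1}J$.

The next lemma is a form of Knutson's geometric vertex decomposition [Kn]. We prove it in the coordinates we need.

**Lemma 3.** *Let $w^-=\min(w,s_iw)$. Then $L_0J_{x'}^w=J_x^{w^-}$, and $L_nJ_{x'}^w=J_x^w$ for $n\ge1$.*

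*Proof.* The projective line $B^-\backslash P_i$ consists of the cosets $B^-\exp(te_i)\bar s_i$, $t\in\mathbb A^1$, and the point $\infty=B^-$. Consider the closed set
$$\Xi=\{(B^-g,c)\in\mathbb P^1\times C_x:\ gc\in X^w\}.$$
Its part over $\mathbb A^1$ is $Y_{x'}^w$, and its fibre over $\infty$ is $Y_x^w$.

Locally $\Xi$ is the preimage of $X^w$ under a morphism to the smooth variety $G/B$. So each of its components has codimension at most $\ell(w)$. The fibre over $\infty$ is empty or has codimension $\ell(w)+1$ in $\mathbb P^1\times C_x$. Therefore $Y_{x'}^w$ is dense in $\Xi$.

Let $f=\varphi t^n+(\text{lower terms})\in J_{x'}^w$. Then $t^{-n}f$ is regular near $t=\infty$ and vanishes on $\Xi$ there, so $\varphi\in J_x^w$. If $n=0$, then $\varphi$ vanishes on the whole projection of $\Xi$ to $C_x$, which is $C_x\cap P_iX^w=Y_x^{w^-}$. This proves the inclusions $\subseteq$.

Filtering by $t$-degree gives
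$$\dim(A_{x'}/J_{x'}^w)_\nu=\sum_{n\ge0}\dim(A_x/L_nJ_{x'}^w)_{s_i(\nu-n\alpha_i)}.$$
Now compute the left side by (1), using the word $(s_i,\mathbf s)$. By the lifting property of Bruhat order, $\delta(s_i,\mathbf q)\ge w$ if and only if $\delta(\mathbf q)\ge w^-$. So the left side equals
$$\dim(A_x/J_x^{w^-})_{s_i\nu}+\sum_{n\ge1}\dim(A_x/J_x^w)_{s_i(\nu-n\alpha_i)}.$$
All the inclusions must therefore be equalities. ∎

## 3. The conormal basis

In this section $G$ is simply laced. Let $N$ be the unipotent radical of $B$, $\mathfrak n$ its Lie algebra, $U=U(\mathfrak n)$, and $A=\mathbb C[N]$. Differentiation at $1$ identifies $A_\nu$ with the dual of $U_\nu$. We use the following notation.

* $e_\gamma\in\mathfrak n$ is a root vector for the positive root $\gamma$.
* $(\partial_if)(g)=\frac d{dt}f(\exp(te_i)g)|_{t=0}$, so that $\langle\partial_if,u\rangle=\langle f,e_iu\rangle$.
* $N_i\subset N$ is the subgroup whose Lie algebra $\mathfrak n_i$ is spanned by the $e_\gamma$ with $\gamma\ne\alpha_i$.
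* $\rho_i:A\to A$ is defined by $(\rho_if)(g\exp(te_i))=f(\bar s_ig\bar s_i^{-1})$ for $g\in N_i$.
* For a word $\mathbf k=(k_1,\dots,k_m)$ in $I$, the space $U_{\mathbf k}$ is the span of all $e_{k_1}^{n_1}\cdots e_{k_m}^{n_m}$ with $n_r\in\mathbb N$.

**Proposition 4.** *There is a homogeneous basis $\mathcal B$ of $A$ with the following properties. Call a subspace* based *if it is spanned by a subset of $\mathcal B$.*

(B1) *For $n\ge0$ the space $\ker\partial_i^{n+1}$ is based, and $\partial_i^n$ sends each basis element in it to a scalar multiple of a basis element.*

(B2) *If $b\in\mathcal B$ and $\partial_ib=0$, then $\rho_ib\in\pm\mathcal B$.*

(B3) *The annihilator $U_{\mathbf k}^\perp\subseteq A$ is based for every word $\mathbf k$.*

(B4) *If $\gamma$ is a positive root, then $\langle b,e_\gamma\rangle\ne0$ for every $b\in\mathcal B$ of degree $\gamma$.*

The basis itself is known. It is dual to the basis of fundamental classes of the components of Lusztig's nilpotent varieties; see [Lu1, Hen]. Properties (B1)–(B3) are analogues of known properties of the canonical and semicanonical bases [Kas, Lu2, Bau]. The key new ingredient is (B4). We prove all four.

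### 3.1. Characteristic cycles

Let $X$ be a smooth connected variety and $Z\subseteq X$ an irreducible closed subvariety. The local Euler obstruction $\mathrm{Eu}_Z$ [Mac] is a constructible function supported on $Z$ and equal to $1$ on its smooth locus. It depends only on $Z$, not on $X$, and it commutes with smooth pullback.

The characteristic cycle of a constructible function is defined linearly by
$$CC(\mathrm{Eu}_Z)=(-1)^{\dim Z}[T_Z^*X],$$
where $T_Z^*X$ is the closure of the conormal bundle of the smooth locus. We use two standard theorems.

**Direct image** ([KS, Proposition 9.4.2]; see also [Hen, §2.1]). Let $F$ be smooth and projective, and let $S\subseteq F\times X$ be a smooth connected closed subvariety. Let $\phi_S(c)$ be the Euler characteristic of the fibre of $S$ over $c\in X$. Then
$$CC(\phi_S)=(-1)^{\dim S}\,\pi_*\iota^![T_S^*(F\times X)].\tag{2}$$
Here $\iota:F\times T^*X\to T^*F\times T^*X$ is the zero section, $\iota^!$ is the refined Gysin map, and $\pi$ is the projection to $T^*X$. The right side is a cycle supported on $\pi(\iota^{-1}T_S^*(F\times X))$.

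**Open embedding** (Ginzburg [Gin, Theorem 3.2]; see also [SV]). Let $f\ne0$ be a regular function on $X$, and put
$$\mathcal G_f=\{(c,\ s\,d\log f(c),\ s):\ f(c)\ne0,\ s\ne0\}\subset T^*X\times\mathbb C.$$
Then $(-1)^{\dim X}CC(1_{\{f\ne0\}})$ is the cycle of the fibre of $\overline{\mathcal G_f}$ over $s=0$. In particular, every irreducible component of that fibre has nonzero coefficient.

### 3.2. Construction of the basis

Let $H$ be the set of oriented edges of the Dynkin diagram. An edge $h$ goes from $h'$ to $h''$, and $\bar h$ denotes its reverse. Fix signs $\epsilon(h)=-\epsilon(\bar h)$. For $\nu=\sum\nu_i\alpha_i$, let $V=\bigoplus V_i$ with $\dim V_i=\nu_i$, and let $G_\nu=\prod GL(V_i)$. For an orientation $\Omega\subset H$ put
$$E_\nu^\Omega=\bigoplus_{h\in\Omega}\operatorname{Hom}(V_{h'},V_{h''}),\qquad \mathbb E_\nu=\bigoplus_{h\in H}\operatorname{Hom}(V_{h'},V_{h''}).$$

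By Gabriel's theorem, the indecomposable representations $M_\gamma$ of $\Omega$ correspond to the positive roots through their dimension vectors, and $\operatorname{End}M_\gamma=\mathbb C$. So $G_\nu$ has finitely many orbits on $E_\nu^\Omega$. Write $S_i=M_{\alpha_i}$.

The invariant functions on the spaces $E_\nu^\Omega$ form an algebra $\mathcal H^\Omega$ under
$$(\phi*\psi)(M)=\int_{M'\subseteq M}\phi(M/M')\,\psi(M'),$$
where the integral over subrepresentations is with respect to Euler characteristic. There is an algebra isomorphism $\kappa^\Omega:U\to\mathcal H^\Omega$ with $e_i\mapsto1_{S_i}$. It sends $e_\gamma$ to a nonzero multiple of $1_{M_\gamma}$ (Ringel, Schofield; see [Rie] and [Lu1, §10]).

The functions $\mathrm{Eu}_{\overline O}$, for $O$ an orbit, form a basis of $\mathcal H^\Omega$ by unitriangularity. A function supported on a closed invariant set involves only orbits in that set. Define the dual basis $\{b_O\}$ of $A$ by
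$$\kappa^\Omega(u)=\sum_O\langle b_O,u\rangle\,\mathrm{Eu}_{\overline O}\qquad(u\in U).$$

To compare orientations, identify $\mathbb E_\nu$ with $T^*E_\nu^\Omega$. A point $z$ corresponds to the covector $v\mapsto\sum_{h\in\Omega}\epsilon(h)\operatorname{tr}(z_{\bar h}v_h)$ at the point $z^\Omega=(z_h)_{h\in\Omega}$. For $\xi\in\operatorname{Lie}G_\nu$, the value of this covector on $\xi\cdot z^\Omega$ is
$$\sum_i\operatorname{tr}(\xi_i\mu_i(z)),\qquad\text{where }\ \mu_i(z)=\sum_{h\in H,\ h''=i}\epsilon(h)z_hz_{\bar h}.\tag{3}$$

The set $\Lambda_\nu=\mu^{-1}(0)$ does not depend on $\Omega$. By (3), it is the union of the conormal bundles of the orbits $O\subseteq E_\nu^\Omega$. Its irreducible components are their closures $Z_O$, each of dimension $\dim E_\nu^\Omega$.

Say that $z\in\Lambda_\nu$ has *type* $\mathbf k=(k_1,\dots,k_m)$ if there are $z$-stable graded subspaces
$$V=V^0\supseteq V^1\supseteq\dots\supseteq V^m=0$$
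with each $V^{r-1}/V^r$ concentrated at the vertex $k_r$, possibly zero. This is a closed condition, and it passes to $z$-stable graded subspaces.

**Lemma 5.** *Up to sign, $b_O$ depends only on the component $Z_O$ of $\Lambda_\nu$, and not on $\Omega$. Moreover, $b_O$ vanishes on $U_{\mathbf k}$ unless every point of $Z_O$ has type $\mathbf k$.*

*Proof.* Let $u=e_{j_1}\cdots e_{j_n}\in U_\nu$. Let $F$ be the variety of complete graded flags in $V$ whose successive quotients, from the top, lie at the vertices $j_1,\dots,j_n$. Then $\kappa^\Omega(u)=\phi_S$, where $S\subseteq F\times E_\nu^\Omega$ consists of the pairs $(V^\bullet,v)$ such that $v$ preserves $V^\bullet$. This is a vector bundle over the homogeneous space $F$.

The tangent space of $S$ at $(V^\bullet,v)$ is spanned by the fibre and the vectors $(\xi\cdot V^\bullet,\xi\cdot v)$. For $i\ne j$, the flag-preserving maps $V_i\to V_j$ and the flag-preserving maps $V_j\to V_i$ are each other's annihilators under the trace pairing. So by (3), a point $(V^\bullet,\eta,z)\in T^*F\times\mathbb E_\nu$ is conormal to $S$ exactly when
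$$z\text{ preserves }V^\bullet\quad\text{and}\quad\eta(\xi\cdot V^\bullet)=-\sum_i\operatorname{tr}(\xi_i\mu_i(z))\ \text{ for all }\xi.\tag{4}$$
This condition does not involve $\Omega$.

Next,
$$\dim S=\dim F+\sum_{h\in\Omega}\#\{r<r':\ j_r=h',\ j_{r'}=h''\}.$$
Reversing an edge $h$ changes this number by $\nu_{h'}\nu_{h''}$ modulo 2. By (2), the map $CC\circ\kappa^\Omega$ on $U_\nu$ is therefore independent of $\Omega$ up to one overall sign. The coefficient of $[Z_O]$ in $CC(\kappa^\Omega(u))$ is $(-1)^{\dim O}\langle b_O,u\rangle$. This proves the first claim.

By (2) and (4), every point in the support of $CC(\kappa^\Omega(u))$ preserves a flag in $F$. Applying this to the monomials that span $U_{\mathbf k}$ proves the second claim. ∎

Let $\mathcal B=\{b_O\}$ for one fixed orientation. Signs do not affect (B1)–(B4), so we may choose $\Omega$ freely in proving each of them.

### 3.3. Proof of (B1)

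Choose $\Omega$ with $i$ a sink. Write $j\sim i$ if $j$ is adjacent to $i$. Let $\varepsilon(M)$ be the codimension of the image of $\bigoplus_{j\sim i}M_j\to M_i$. Then $M\cong M_0\oplus S_i^{\varepsilon(M)}$ with $\varepsilon(M_0)=0$. This gives a bijection $O\mapsto O_0$ from the orbits in $E_\nu^\Omega$ with $\varepsilon=n$ to the orbits in $E_{\nu-n\alpha_i}^\Omega$ with $\varepsilon=0$.

The locus $\{\varepsilon\ge n\}$ is closed, and $\{\varepsilon=n\}$ is open in it. The latter is a locally trivial fibration over the Grassmannian of codimension $n$ subspaces of $V_i$. Its fibre is $\{\varepsilon=0\}\subseteq E^\Omega_{\nu-n\alpha_i}$. Hence
$$\mathrm{Eu}_{\overline O}(M)=\mathrm{Eu}_{\overline{O_0}}(M_0)\qquad\text{if }\varepsilon(O)=\varepsilon(M)=n.$$

For $u\in U$, the function $\kappa^\Omega(e_i^nu)$ is supported on $\{\varepsilon\ge n\}$. Its value at a point $M$ with $\varepsilon(M)=n$ is $n!\,\kappa^\Omega(u)(M_0)$. Comparing coefficients gives
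$$\partial_i^nb_O=n!\,b_{O_0},\qquad\partial_i^{n+1}b_O=0\qquad\text{for }n=\varepsilon(O).$$
Consequently, if $f=\sum c_Ob_O\ne0$ and $n$ is the largest value of $\varepsilon(O)$ with $c_O\ne0$, then
$$\partial_i^nf=n!\sum_{\varepsilon(O)=n}c_Ob_{O_0}\ne0.\tag{5}$$
So $\ker\partial_i^{n+1}$ is spanned by the $b_O$ with $\varepsilon(O)\le n$, and (B1) follows.

### 3.4. Proof of (B2)

Keep this $\Omega$, and obtain $\Omega'$ by reversing the arrows at $i$. Let $\mathcal C$ be the class of representations of $\Omega$ with $\varepsilon=0$. Let $\mathcal C'$ be the class of representations of $\Omega'$ for which $M_i\to\bigoplus_{j\sim i}M_j$ is injective. Both classes are open and closed under extensions.

The reflection functor $\Sigma$ replaces $M_i$ by $\ker(\bigoplus_{j\sim i}M_j\to M_i)$. It is an equivalence $\mathcal C\to\mathcal C'$, and it and its inverse preserve short exact sequences. The induced bijection on subobjects with both sub and quotient in these classes is constructible, since on both sides such a subobject is determined by its components at the vertices $j\ne i$. Hence $\Sigma$ induces an algebra isomorphism $\Sigma_*$ from the functions supported on $\mathcal C$ to the functions supported on $\mathcal C'$.

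We claim that, for $u\in U(\mathfrak n_i)$, the function $\kappa^\Omega(u)$ is supported on $\mathcal C$ and
$$\Sigma_*\kappa^\Omega(u)=\kappa^{\Omega'}(\operatorname{Ad}(\bar s_i^{-1})u).\tag{6}$$
It suffices to check this on the generators $e_j$ ($j\ne i$) and $[e_j,e_i]$ ($j\sim i$). For $e_j$ with $j\not\sim i$, both sides are $1_{S_j}$. For $j\sim i$, let $M$ and $M'$ be the indecomposables of dimension $\alpha_i+\alpha_j$ for $\Omega$ and $\Omega'$. Then
$$\kappa^\Omega([e_j,e_i])=1_M,\qquad\kappa^{\Omega'}([e_i,e_j])=1_{M'},\qquad\Sigma S_j=M',\qquad\Sigma M=S_j.$$
Also $\operatorname{Ad}(\bar s_i^{-1})$ sends $e_j\mapsto[e_i,e_j]$ and $[e_j,e_i]\mapsto e_j$. This proves (6).

The open sets $\mathcal C\cap E_\nu^\Omega$ and $\mathcal C'\cap E_{s_i\nu}^{\Omega'}$ are principal bundles for general linear groups over a common base. This base parametrizes the maps along the edges not meeting $i$, together with a subspace of codimension $\nu_i$ in $\bigoplus_{j\sim i}V_j$. An orbit $O\subseteq\mathcal C$ and its image $O'=\Sigma O$ are the preimages of the same subset of the base. Thus $\mathrm{Eu}_{\overline O}(L)=\mathrm{Eu}_{\overline{O'}}(\Sigma L)$ for $L\in\mathcal C$.

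Orbits outside these open sets contribute nothing on them. So (6) gives
$$\langle b_O,u\rangle=\langle b_{O'},\operatorname{Ad}(\bar s_i^{-1})u\rangle\qquad(u\in U(\mathfrak n_i)).$$
That is, $b_O(\bar s_ig\bar s_i^{-1})=b_{O'}(g)$ for $g\in N_i$.

Finally, functions in $\kappa^{\Omega'}(Ue_i)$ are supported on the closed complement of $\mathcal C'$. So $b_{O'}$ vanishes on $Ue_i$, which means that it is right invariant under $\exp(\mathbb Ce_i)$. Therefore $\rho_ib_O=b_{O'}$, and Lemma 5 gives (B2).

### 3.5. Proof of (B3)

Let $\mathcal B_{\mathbf k}$ be the set of basis elements whose component consists of points of type $\mathbf k$. By Lemma 5, all other basis elements vanish on $U_{\mathbf k}$. So it suffices to show that no nonzero combination $f=\sum c_Ob_O$ of elements of $\mathcal B_{\mathbf k}$ vanishes on $U_{\mathbf k}$.

We use induction on the length of $\mathbf k$. For the empty word, $f$ is a nonzero constant. Otherwise write $\mathbf k=(i,\mathbf k')$, and choose $\Omega$ with $i$ a sink.

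Suppose that $Z_O$ has type $\mathbf k$. We show that $Z_{O_0}$ has type $\mathbf k'$. Let $z$ lie in the conormal bundle of $O_0$. Then $z\oplus S_i^{\varepsilon(O)}$ satisfies $\mu=0$ and lies over $O$, so it belongs to $Z_O$. Hence it has type $\mathbf k$, and so does $z$. Since $\varepsilon(O_0)=0$, the representation $z$ has no nonzero quotient concentrated at $i$. Thus $z$ has type $\mathbf k'$. By closedness, so does every point of $Z_{O_0}$.

By (5), some $\partial_i^nf$ is therefore a nonzero combination of elements of $\mathcal B_{\mathbf k'}$. By induction it does not vanish on $U_{\mathbf k'}$. So $f$ does not vanish on $e_i^nU_{\mathbf k'}\subseteq U_{\mathbf k}$.

### 3.6. Proof of (B4)

The claim is clear for simple roots, so assume that $\gamma$ is not simple. Put $E=E_\gamma^\Omega$ and $d=\dim E$, and let $O\subset E$ be the orbit of $M_\gamma$. We must show that every component of $\Lambda_\gamma$ occurs in $CC(1_O)$.

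Since $\gamma$ is a root, $\dim G_\gamma=d+1$. Since $\operatorname{End}M_\gamma=\mathbb C$, the orbit $O\cong G_\gamma/\mathbb C^*$ is open and affine. Its complement is therefore a hypersurface $\{f_0=0\}$, the discriminant studied in [BM]. The polynomial $f_0$ is a semi-invariant.

*Step 1: a generic equation for the discriminant.* For a character $\chi=\prod\det_i^{\chi_i}$ of $G_\gamma$ and $\beta=\sum\beta_i\alpha_i$, write $\chi\cdot\beta=\sum\chi_i\beta_i$. No positive root other than $\gamma$ is proportional to $\gamma$. So there is a character $\theta$ with $\theta\cdot\gamma=0$ and $\theta\cdot\beta\ne0$ for all other positive roots $\beta$.

The character $\theta$ defines an invertible function $f_\theta$ on $O\cong G_\gamma/\mathbb C^*$. For large $r$, the function $f=f_\theta f_0^r$ is a polynomial with $\{f\ne0\}=O$, and its character $\chi$ satisfies
$$\chi\cdot\gamma=0,\qquad\chi\cdot\beta\ne0\ \text{ for all positive roots }\beta\ne\gamma.\tag{7}$$

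*Step 2: a deformation of $\Lambda_\gamma$.* Put
$$\mathcal X=\{(z,s)\in\mathbb E_\gamma\times\mathbb C:\ \mu_i(z)=s\chi_i\,\mathrm{id}_{V_i}\text{ for all }i\}.$$
The sum of the traces of these equations is identically zero. So $\mathcal X$ is cut out by $d$ equations in a space of dimension $2d+1$, and each of its components has dimension at least $d+1$. Its fibre over $s=0$ is $\Lambda_\gamma$, which has dimension $d$. Hence $\mathcal X\cap\{s\ne0\}$ is dense in $\mathcal X$.

*Step 3: $\mathcal X\cap\{s\ne0\}=\mathcal G_f$.* By (3), the condition $(z,s)\in\mathcal X$ says that the covector $z$ takes the value $s\sum\chi_i\operatorname{tr}\xi_i$ on $\xi\cdot z^\Omega$, for every $\xi$. Let $s\ne0$.

Suppose $z^\Omega\notin O$. Then $z^\Omega$ is decomposable. Let $\xi$ be the projection onto an indecomposable summand, whose dimension vector is a root $\beta\ne\gamma$. Then $\xi\cdot z^\Omega=0$, so the condition forces $s\,\chi\cdot\beta=0$. This contradicts (7).

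Suppose $z^\Omega\in O$. Then the vectors $\xi\cdot z^\Omega$ span $E$, and $d\log f$ takes the value $\sum\chi_i\operatorname{tr}\xi_i$ on $\xi\cdot z^\Omega$. So the condition says exactly that the covector $z$ is $s\,d\log f(z^\Omega)$.

By Steps 2 and 3, the fibre of $\overline{\mathcal G_f}$ over $s=0$ is all of $\Lambda_\gamma$. By Ginzburg's theorem, every component of $\Lambda_\gamma$ occurs in $CC(1_O)$. This proves (B4), and with it Proposition 4. ∎

## 4. Proof of Theorem 1

Regard $A_x$ as a graded subalgebra of $A$ through the orbit map $N\to C_x$, $g\mapsto gxB$.

**The subspace $J_x^w\subseteq A$ is based for all $x,w\in W$.** We use descending induction on $\ell(x)$.

Let $x=w_0$, so that $A_x=A$. Choose a reduced word $\mathbf k=(k_1,\dots,k_m)$ for $ww_0$. Then $X^w=P_{k_1}\cdots P_{k_m}w_0B/B$, and the points
$$\exp(t_1e_{k_1})\cdots\exp(t_me_{k_m})\,w_0B$$
are dense in $X^w$. Taylor expansion in the $t_r$ gives
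$$J_{w_0}^w=U_{\mathbf k}^\perp,\tag{8}$$
which is based by (B3).

If $x\ne w_0$, choose $i$ with $x'=s_ix>x$. On $A_{x'}=A_x[t]$, the operator $\partial_i$ is $\partial/\partial t$. For $\varphi\in A_x$, let $\hat\varphi\in A_{x'}$ be the corresponding polynomial that is constant in $t$. By Lemma 3,
$$\{\hat\varphi:\ \varphi\in J_x^w\}=\partial_i\bigl(J_{x'}^w\cap\ker\partial_i^2\bigr).$$
By induction and (B1), this is a based subspace of $\ker\partial_i$.

As functions on $N$, we have $\hat\varphi(\bar s_ig\bar s_i^{-1})=\varphi(g)$ for $g\in N_i$. Also $\varphi$ is right invariant under $\exp(\mathbb Ce_i)$, because $x^{-1}\alpha_i>0$. Thus $\rho_i\hat\varphi=\varphi$, and $J_x^w$ is based by (B2).

**(a)⇔(c).** The weight space of weight $\gamma_j$ in $T_xC_x$ is spanned by the image of $e_{\gamma_j}$. So (a) says that $\langle f,e_{\gamma_j}\rangle=0$ for all $f\in(J_x^w)_{\gamma_j}$. This holds if $(J_x^w)_{\gamma_j}=0$. Otherwise $(J_x^w)_{\gamma_j}$ contains an element of $\mathcal B$, and (a) fails by (B4).

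**(b)⇔(c).** We have $\dim(A_x)_{\gamma_j}=\#\{\mathbf a:|\mathbf a|=\gamma_j\}$. Compare this with (1).

**(c)⇔(d).** Let $D=\{\nu\in\Gamma_x:\gamma_j-\nu\in\Gamma_x\}$. Multiplication by monomials shows that (c) holds if and only if $(J_x^w)_\nu=0$ for all $\nu\in D$.

The class $i_x^*[\mathcal O_{X^w}]$ is the numerator of the Hilbert series of $Y_x^w$ [Kn; GK1, Lemma 5.2]. Therefore
$$1-i_x^*[\mathcal O_{X^w}]=\prod_k(1-e^{-\gamma_k})\cdot\sum_\nu\dim(J_x^w)_\nu\,e^{-\nu}.$$
In the ring of formal series in the $e^{-\nu}$, $\nu\in\Gamma_x$, the series with no exponent in $D$ form an ideal, and $\prod_k(1-e^{-\gamma_k})$ is a unit. So (c) holds if and only if the left side has no exponent in $D$. Since $c_0=1$, this is (d). ∎

## 5. Proof of Theorem 2

Objects attached to $\tilde G$ carry a tilde. We use the standard facts that $e_i=\sum_{p\in i}e_p$, that $\bar s_i=\prod_{p\in i}\bar s_p$, and that $G/B\subseteq\tilde G/\tilde B$, with $X^w\subseteq\tilde X^w$ and $C_x\subseteq\tilde C_x$. For $w\in W$ and $p\in i$, we have $s_iw>w$ in $W$ if and only if $s_pw>w$ in $\tilde W$.

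For symplectic groups, the next statement is known from standard monomial theory; see [LR].

**Proposition 6.** *For $x,w\in W$, the image $K_x^w$ of $\tilde J_x^w$ under the restriction $\tilde A_x\to A_x$ equals $J_x^w$. That is, $Y_x^w=\tilde Y_x^w\cap C_x$ as schemes.*

*Proof.* Clearly $K_x^w\subseteq J_x^w$, with equality for $x=1$. Assume equality for $x$ and all $w$, and let $x'=s_ix>x$.

The map
$$((t_p)_{p\in i},c)\mapsto\prod_{p\in i}\bigl(\exp(t_pe_p)\bar s_p\bigr)\,c$$
identifies $\tilde A_{x'}$ with $\tilde A_x[t_p:p\in i]$. The factors in the product commute. Restriction to $A_{x'}=A_x[t]$ sends each $t_p$ to $t$.

By induction on the $t$-degree, it suffices to prove $L_nK_{x'}^w\supseteq L_nJ_{x'}^w$ for all $n$. Put $w^-=\min(w,s_iw)$. By Lemma 3, we need only show
$$L_0K_{x'}^w\supseteq J_x^{w^-},\qquad L_1K_{x'}^w\supseteq J_x^w.\tag{9}$$

The variety $\tilde X^{w^-}$ contains $\tilde X^w$ and is stable under $\tilde P_p$ for each $p\in i$. So each element of $\tilde J_x^{w^-}$, viewed as a constant polynomial, lies in $\tilde J_{x'}^w$. Restricting and using the induction hypothesis gives the first inclusion in (9). If $w=w^-$, the second follows from the first.

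Suppose now that $w=s_iw^-$. Put $w_p=s_pw^-\in\tilde W$ for $p\in i$. We claim that
$$\tilde J_x^w=\sum_{p\in i}\tilde J_x^{w_p}.\tag{10}$$
We have $w_p\le w$ for each $p$. Conversely, suppose $v\ge w_p$ for all $p\in i$. Let $\tilde W_q$ be the maximal parabolic subgroup omitting the vertex $q$. Then $\tilde W_qw=\tilde W_qw_p$, where $p=q$ if $q\in i$, and $p\in i$ is arbitrary otherwise. So $\tilde W_qv\ge\tilde W_qw$ in the quotient Bruhat order for every $q$. By Deodhar's criterion [BB, Theorem 2.6.1], this implies $v\ge w$.

Thus $\bigcap_p\tilde X^{w_p}=\tilde X^w$ as sets. Scheme-theoretic intersections of Schubert varieties are reduced [Ram], so the equality holds as schemes. Intersecting with $\tilde C_x$ and using the first fact of §2 gives (10).

Let $\varphi\in\tilde J_x^{w_p}$. Lemma 3, applied in $\tilde G$ to $s_px>x$, gives $\psi\in\tilde A_x$ with $\varphi t_p+\psi\in\tilde J_{s_px}^{w_p}$. For $q\in i\setminus\{p\}$ we have $s_qw_p>w_p$, so $\tilde X^{w_p}$ is stable under $\tilde P_q$. The same polynomial therefore lies in $\tilde J_{x'}^{w_p}\subseteq\tilde J_{x'}^w$.

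Restricting shows that $\varphi|_{C_x}\in L_1K_{x'}^w$. By (10) and the induction hypothesis, these restrictions span $J_x^w$. This proves (9). ∎

*Proof of Theorem 2.* By Proposition 6,
$$T_xY_x^w=T_xC_x\cap T_x\tilde Y_x^w.$$
The root vector $e_{\gamma_j}=\operatorname{Ad}(\bar s_{i_1}\cdots\bar s_{i_{j-1}})e_{i_j}$ is a sum of nonzero root vectors for the distinct roots $\tilde\gamma_{j,p}$, $p\in i_j$. These roots form one $\sigma$-orbit. The space $T_x\tilde Y_x^w$ is stable under $\tilde T$ and under $\sigma$.

Hence $\gamma_j$ is a weight of $T_xY_x^w$ if and only if one, equivalently each, $\tilde\gamma_{j,p}$ is a weight of $T_x\tilde Y_x^w$. Now apply Theorem 1 to $\tilde G$. ∎

## 6. Examples

**Example 7 (types $D_4$ and $G_2$).** In $D_4$, let $2$ be the central vertex, $x=w_0$, and $\mathbf s=(s_1,s_3,s_4,s_2)^3$. The letter $s_1$ occupies positions $1,5,9$, and $s_2$ occupies positions $4,8,12$. The highest root is
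$$\theta=\gamma_8=\gamma_5+\gamma_9=\gamma_1+\gamma_5+\gamma_{12}.$$
Deleting positions $5,9$ leaves no subword $s_2s_1$. Deleting positions $1,5,12$ leaves no subword $s_1s_2$. The same holds with $s_3$ or $s_4$ in place of $s_1$.

On the other hand, $\gamma_1+\gamma_5+\gamma_9=\theta+\alpha_1$ and $\gamma_4+\gamma_8+\gamma_{12}=2\theta$. So no decomposition of $\theta$ deletes all occurrences of a letter. By Theorem 1,
$$\theta\text{ is a weight of }T_{w_0}X^w\iff w\le s_1s_3s_4\ \text{ or }\ w=s_2.$$

For $w=s_2$, this weight does not come from a $T$-stable curve, since $s_\theta w_0=s_1s_3s_4$. For $w=s_1s_2$, the one-letter test of [GK1] is passed, but $\theta$ is not a tangent weight.

The word $\mathbf s$ is the unfolding of a reduced word for the longest element of $G_2$. By Theorem 2, the highest root of $G_2$ is a weight of $T_{w_0}X^w$ exactly when $\ell(w)\le1$.

**Example 8 (unfolding is necessary).** In type $C_3$, let $\theta=2\alpha_1+2\alpha_2+\alpha_3$, $x=w_0$, and $w=s_\theta w_0$. Then $\theta$ is a curve weight, and hence a tangent weight.

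We have $ww_0=s_1s_2s_3s_2s_1$. By (8), the space $(A/J_{w_0}^w)_\theta$ is dual to the span of the nine monomials
$$e_1^ae_2^be_3e_2^{2-b}e_1^{2-a},\qquad0\le a,b\le2.$$
(The proof of (8) is valid in every type.) But $\theta$ has ten partitions into positive roots, so $(J_{w_0}^w)_\theta\ne0$. Thus conditions (b) and (c) of Theorem 1 fail in $C_3$ itself, although (a) holds.
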